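\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[The optimal constant in Escobar's inequality]{The optimal constant in Escobar's Steklov inequality tends to $3/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $c_n$ be the infimum of the first nonzero Steklov eigenvalue over compact $n$-manifolds with $\Ric\ge0$ and boundary principal curvatures at least $1$. Escobar proved $c_n\ge1/2$ and conjectured $c_n=1$. The conjecture was recently disproved by deforming the Euclidean ball. We show that $c_n\le\frac{3n-2}{4(n-1)}$ for every $n\ge3$. We also prove the lower bound
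$\sigma_1\ge\frac{3n-2}{4(n-1)}-C(|M|/|\partial M|)^{1/3}$
with an absolute constant $C$. Thus our examples are optimal in every dimension in the limit $|M|/|\partial M|\to0$. It also follows that $\lim_{n\to\infty}c_n=3/4$ and $\inf_n c_n>1/2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a smooth compact connected Riemannian manifold with nonempty boundary $\Sigma$ and outward unit normal $\nu$. Its first nonzero Steklov eigenvalue is
\[
\sigma_1(M)=\inf\Big\{\int_M|\nabla f|^2:\ \int_\Sigma f=0,\ \int_\Sigma f^2=1\Big\}.
\]
Put $\II(X,Y)=g(\nabla_X\nu,Y)$. Call $M$ \emph{admissible} if $\Ric\ge0$ and $\II\ge g|_\Sigma$. The hypothesis $\II\ge\kappa g|_\Sigma$ with $\kappa>0$ reduces to this one by scaling. Define
\[
c_n=\inf\{\sigma_1(M): M^n\text{ admissible}\},\qquad m(M)=\frac{|M|}{|\Sigma|}.
\]

\subsection*{Previous results}
Payne \cite{Payne}, for plane domains, and Escobar \cite{E1}, for surfaces, proved $\sigma_1\ge1$; thus $c_2=1$. For $n\ge3$, Escobar \cite{E1} proved $\sigma_1>1/2$, and he conjectured \cite{E2} that $\sigma_1\ge1$. Xia and Xiong \cite{XX} proved the conjecture under nonnegative sectional curvature. Duncan and Kumar \cite{DK} and Liu and Yang \cite{LY} improved the bound $1/2$ by amounts that depend on further geometric data.

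The conjecture was disproved in August 2026. Sun, Wang and Wang \cite{SWW} used small conformal perturbations of the Euclidean ball; the version of their paper that we use shows $c_n<1$ for $n\ge100$. Independently, Girouard and H\'eli\`ere \cite{GH} showed $c_3<1$ by a polynomial deformation of the Euclidean metric. Li and Zhao \cite{LZ} gave related perturbative counterexamples for the boundary Laplacian. To our knowledge, no upper bound for $c_n$ staying away from $1$ was known, and no lower bound better than $c_n\ge1/2$.

\subsection*{New results}
Set
\[
\theta_n=\frac{3n-2}{4(n-1)}=\frac34+\frac1{4(n-1)},
\qquad\text{so that}\quad \theta_3=\frac78,\quad\theta_4=\frac56,\quad\theta_5=\frac{13}{16}.
\]

\begin{mainthm}\label{A}
For every $n\ge3$ and every $\zeta>0$ there is a smooth metric $g$ on the closed $n$-ball with
\[
\Ric>0,\qquad \II>g|_\Sigma,\qquad \sigma_1<\theta_n+\zeta,\qquad m<\zeta .
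\]
\end{mainthm}

\begin{mainthm}\label{B}
There is an absolute constant $C$ such that every admissible manifold of any dimension $n\ge3$ satisfies
\[
\sigma_1(M)\ge\theta_n-C\,m(M)^{1/3}.
\]
\end{mainthm}

\begin{maincor}\label{C}
\begin{enumerate}
\item[(a)] For all $n\ge3$ we have $\theta_n-Cn^{-1/3}\le c_n\le\theta_n$. In particular,
\[\lim_{n\to\infty}c_n=\frac34 .\]
\item[(b)] For each fixed $n\ge3$,
\[\lim_{\zeta\downarrow0}\ \inf\{\sigma_1(M):M^n\text{ admissible},\ m(M)<\zeta\}=\theta_n.\]
\item[(c)] There is an absolute constant $c_*>1/2$ such that $c_n\ge c_*$ for all $n\ge 3$.
\end{enumerate}
\end{maincor}

So the conjecture fails by an explicit factor in every dimension $n\ge3$, and this factor is asymptotically sharp. We do not determine $c_n$ for any fixed $n\ge3$. We conjecture that $c_n=\theta_n$; note that $\theta_2=1=c_2$.

Sections \ref{sec:ex} and \ref{sec:low} prove Theorems \ref{A} and \ref{B} and are independent of each other.

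\section{The examples}\label{sec:ex}

The examples are thin domains fibred over an interval. The fibres are long pieces of a cigar, which for $n=3$ is Hamilton's cigar. A small correction to the coefficient of $dx^2$ trades Ricci curvature in the direction of the interval for convexity of the boundary.

Fix $n\ge3$. We choose three small parameters $\tau,\eta,\lambda$, in this order.

\subsection*{Step 1: the profile}
For $|t|<\pi/2$ let $x=\int_0^t(\cos z)^{n/2}\,dz$. Then $x$ ranges over a bounded interval $(-L_0,L_0)$. Regard
\[
w=\cos t,\qquad u=\sin t,\qquad h_0=w^n
\]
as functions of $x$. Since $d/dx=w^{-n/2}\,d/dt$, we have
\[
u'=w^{1-n/2},\qquad
\frac{w''}{w}=-w^{-n}\Big(1+\frac n2\tan^2t\Big)<0,\qquad
h_0''=-n+\frac{n(n-2)}2\tan^2t .
\]
Hence the operator $\mathcal Lh=-h''-(n-2)(w''/w)h$ satisfies $\mathcal Lh_0=2(n-1)$. Also, by one integration by parts,
\begin{equation}\label{model}
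\frac{\int_{-L_0}^{L_0}(u')^2w^{n-2}h_0\,dx}{\int_{-L_0}^{L_0}u^2w^{n-2}\,dx}
=\frac{\int_{-\pi/2}^{\pi/2}(\cos t)^{3n/2}\,dt}{\int_{-\pi/2}^{\pi/2}\sin^2t\,(\cos t)^{3n/2-2}\,dt}
=\frac{3n-2}{2}.
\end{equation}
The number $\theta_n$ is the quotient of \eqref{model} by $2(n-1)$.

We now cut off the ends, where $w$ vanishes. Let $h_1$ be the even solution of $\mathcal Lh_1=0$ with $h_1(0)=1$. Since $w''<0$, the function $h_1$ is convex and increasing on $[0,L_0)$. For $\tau\in(0,1)$ put $h=h_0-\tau h_1$. Then $h$ is even, $h'<0$ on $(0,L_0)$, and $h$ has a unique positive zero $L<L_0$. Moreover $L\to L_0$ as $\tau\to0$.

The function $R=h/w$ is smooth near $[-L,L]$, is positive on $(-L,L)$, and has simple zeros at $\pm L$. The equation $\mathcal Lh=2(n-1)$ becomes
\begin{equation}\label{G}
G:=-\frac{(w^2R')'}{w}=2(n-1)+(n-1)w''R .
\end{equation}

\subsection*{Step 2: the manifold and the metric}
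For $\eta\in(0,1)$, equip $\mathbb R^{n-1}$ with the smooth metric
\[
\bar g=dr^2+\varphi(r)^2g_{S^{n-2}},\qquad \varphi(r)=\eta\tanh(r/\eta).
\]
Its sectional curvatures are $-\varphi''/\varphi$ and, if $n\ge4$, $(1-(\varphi')^2)/\varphi^2$. They are positive everywhere, including at the origin. Define
\[
q(r)=\varphi(r)^{2-n}\int_0^r\varphi^{n-2},\qquad \psi(r)=\int_0^rq .
\]
Then $\psi\ge0$ is smooth on $\mathbb R^{n-1}$ and $\Delta_{\bar g}\psi=1$. Since $\varphi$ is increasing and $\varphi\le\eta$,
\begin{equation}\label{q}
r-\eta\int_0^\infty(1-\tanh^{n-2}z)\,dz\le q(r)\le r .
\end{equation}
On $[-L,L]$ put
\[
\rho=\sqrt{R^2+2\eta R},\qquad \ell=-(1-\eta)(n-1)ww''>0 .
\]
For $y\in\mathbb R^{n-1}$ write $r=|y|$, and let
\[
M=\{(x,y):|x|\le L,\ F\le0\},\qquad F=\tfrac12\big(r^2-\rho(x)^2\big).
\]
The function $\rho^2$ is $L^2-x^2$ times a smooth positive function, so $M$ is diffeomorphic to the closed $n$-ball. For $\lambda>0$, give $M$ the metric
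\begin{equation}\label{metric}
g_\lambda=N^2dx^2+\lambda^2w(x)^2\,\bar g,\qquad N=1+\lambda^2\ell(x)\psi(y).
\end{equation}
In Steps 3 and 4, limits as $\lambda\to0$ are taken with $\tau,\eta$ fixed and are uniform on $M$.

\subsection*{Step 3: Ricci curvature}
The slices $\{x=\text{const}\}$ have unit normal $e_0=N^{-1}\partial_x$ and metric $\hat g=\lambda^2w^2\bar g$. They are umbilic, with principal curvature $\omega=w'/(wN)$. For a unit vector $e$ tangent to a slice, the Riccati, Codazzi and Gauss equations give
\begin{align*}
\Ric(e_0,e_0)&=-(n-1)(e_0\omega+\omega^2)-N^{-1}\Delta_{\hat g}N\\
&=-(n-1)\frac{w''}{w}-\frac{\ell}{w^2}+O(\lambda^2)=-\eta(n-1)\frac{w''}{w}+O(\lambda^2),\\
\Ric(e_0,e)&=-(n-2)\,e(\omega)=O(\lambda),\\
\Ric(e,e)&=\Ric_{\hat g}(e,e)-e_0\omega-(n-1)\omega^2-N^{-1}\nabla^2_{\hat g}N(e,e)\ge c\lambda^{-2}-O(1),
\end{align*}
with $c>0$. Since $w''<0$ on $[-L,L]$, we get $\Ric>0$ for all small $\lambda$.

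\subsection*{Step 4: convexity}
On $(-L,L)$ define
\[
K=-\frac{(w^2\rho')'}{w}+\frac{\ell\,q(\rho)}{w}.
\]
Fix $\kappa\in(0,2(n-1))$. We claim that
\begin{equation}\label{K}
K>\kappa\ \text{ on }(-L,L)\qquad\text{if $\eta$ is small enough.}
\end{equation}
Write $\rho=\Phi(R)$ with $\Phi(z)=\sqrt{z^2+2\eta z}$. Then $\Phi'\ge1$ and $\Phi''<0$, so
\[
-(w^2\rho')'/w=\Phi'(R)G-w\,\Phi''(R)(R')^2\ge\Phi'(R)G .
\]
Where $G\ge0$, the right side is at least $G$. By \eqref{G}, the set $\{G\le0\}$ is a compact subset of $(-L,L)$, and on it $\Phi'(R)\to1$ uniformly as $\eta\to0$. Finally, $R\le\rho\le R+\eta$ and \eqref{q} show that $\ell q(\rho)/w\to-(n-1)w''R$ uniformly. Now \eqref{K} follows from \eqref{G}.

Fix such an $\eta$. With indices $a,b,c$ referring to $y$, the Christoffel symbols of \eqref{metric} with upper index $x$ are $O(\lambda^2)$. The others are
\[
\Gamma^a_{xx}=-\frac{N\ell}{w^2}\bar\nabla^a\psi,\qquad
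\Gamma^a_{xb}=\frac{w'}w\delta^a_b,\qquad \Gamma^a_{bc}=\bar\Gamma^a_{bc}.
\]
So, as $\lambda\to0$, the Hessian $\nabla^2_{g_\lambda}F$ converges uniformly to the smooth tensor
\[
\mathcal H=\bar\nabla^2\big(\tfrac12r^2\big)-2\frac{w'}{w}\,r\,dr\,dx
+\Big(\frac{\ell\,r\,q(r)}{w^2}-\frac{(\rho^2)''}{2}\Big)dx^2 ,
\]
where $\bar\nabla^2(\frac12r^2)=dr^2+r\varphi\varphi'g_{S^{n-2}}$. Also $\lambda|dF|_{g_\lambda}\to r/w$ and $g_\lambda\to dx^2$ uniformly. On $T\partial M$ we have $\II=\nabla^2F/|dF|$, and therefore
\begin{equation}\label{limit}
|dF|_{g_\lambda}\big(\II-\kappa\lambda\,g_\lambda\big)\longrightarrow \mathcal H-\kappa\frac rw\,dx^2
\end{equation}
uniformly with respect to any fixed background metric.

The limit form is positive definite on $T\partial M$. At the two tips $(\pm L,0)$, the tangent space is $\ker dx$ and the form equals $\bar g$. At any other boundary point, the tangent space is the sum of $TS^{n-2}$ and the line spanned by $Z=\partial_x+\rho'\partial_r$. These summands are orthogonal for the form. On the first, the form is $r\varphi\varphi'g_{S^{n-2}}>0$. On $Z$ its value is
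\[
-\rho\rho''-2\frac{w'}w\rho\rho'+\frac{\ell\rho\,q(\rho)}{w^2}-\kappa\frac\rho w=\frac\rho w\,(K-\kappa)>0 .
\]
Since $\partial M$ is compact, \eqref{limit} gives $\II>\kappa\lambda\,g_\lambda$ for all small $\lambda$.

\subsection*{Step 5: the eigenvalue}
The reflection $x\mapsto-x$ is an isometry and $u(x)$ is odd, so $u$ has boundary mean zero. Since $N\ge1$ and $\varphi\le\eta$,
\begin{align*}
\int_M|\nabla u|^2&\le|S^{n-2}|\,\lambda^{n-1}\eta^{n-2}\int_{-L}^L(u')^2w^{n-1}\rho\,dx,\\
\int_{\partial M}u^2&\ge|S^{n-2}|\,\lambda^{n-2}\eta^{n-2}\int_{-L}^Lu^2w^{n-2}\tanh^{n-2}(\rho/\eta)\,dx .
\end{align*}
Thus $\sigma_1(g_\lambda)\le\lambda\,\mathcal R(\tau,\eta)$, where $\mathcal R$ is the quotient of the two integrals on the right. By dominated convergence and \eqref{model},
\[
\lim_{\tau\to0}\lim_{\eta\to0}\mathcal R(\tau,\eta)=\frac{3n-2}2 .
\]
Choose $\kappa$ close to $2(n-1)$, then $\tau$, and then $\eta$, so that $\mathcal R/\kappa<\theta_n+\zeta$ and \eqref{K} holds. For small $\lambda$, the metric $g=(\kappa\lambda)^2g_\lambda$ has $\Ric>0$, $\II>g|_\Sigma$ and $\sigma_1\le\mathcal R/\kappa$. It also has $m=O(\lambda^2)$. This proves Theorem \ref{A}. \qed

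\section{The lower bound}\label{sec:low}

We apply Reilly's formula to the solution of a Neumann problem whose data are the eigenfunction, weighted by powers of the local thickness of $M$. This follows the duality approach to the Brascamp--Lieb inequality \cite{BL}, as used by Kolesnikov and Milman \cite{KM}. A general manifold has no obvious thickness function, so we define one by a capillary problem.

\subsection{Results used}
We use three known results.

\medskip\noindent\textbf{Reilly's formula} \cite{Reilly}. If $\phi$ is smooth, $X=\nabla\phi$, $X^T$ is the part of $X$ tangent to $\Sigma$, and $H=\tr\II$, then
\[
\int_M\big((\Delta\phi)^2-|\nabla^2\phi|^2-\Ric(X,X)\big)
=\int_\Sigma\big(H\phi_\nu^2-2X^T(\phi_\nu)+\II(X^T,X^T)\big).
\]

\medskip\noindent\textbf{Capillary problem with positive gravity} (\cite[Theorem 1.3]{Zhou} and the consequence stated after it; see also \cite{LW}). Let $M$ be a compact Riemannian manifold with smooth boundary. Let $\Psi:\mathbb R\to\mathbb R$ be smooth with $\inf\Psi'>0$, and let $|\beta|<1$. Then the problem
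\[
\mathcal Mz:=\dv\frac{\nabla z}{\sqrt{1+|\nabla z|^2}}=\Psi(z)\ \text{ in }M,\qquad
\frac{z_\nu}{\sqrt{1+|\nabla z|^2}}=\beta\ \text{ on }\Sigma
\]
has a solution that is smooth up to the boundary.

\medskip\noindent\textbf{E. Milman's theorem} \cite{Mil11} (a sharpening of \cite{Mil09}). Let $M$ be compact, connected and orientable, with $\Ric\ge0$ and strictly convex boundary. Let $\mu$ be its normalized volume. Suppose that $r>0$, $\beta\in(\frac12,1)$, and
\[
\mu(A)\ge\tfrac12\quad\Longrightarrow\quad\mu\{\operatorname{dist}(\cdot,A)<r\}\ge\beta
\]
for all Borel sets $A$. Then the Cheeger constant of $M$ is at least $(2\beta-1)/r$. By Cheeger's inequality, the first nonzero Neumann eigenvalue is then at least $(2\beta-1)^2/(4r^2)$, independently of the dimension.

Milman states this for geodesically convex domains, on which $\Ric\geq 0$, in a complete manifold. Our $M$ becomes such a domain after attaching $\Sigma\times[0,\infty)$ with a metric $dt^2+g_t$, where $g_t$ increases with $t$.

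\subsection{Normalization}
Let $M^n$ be admissible, $n\ge3$. We may assume that $M$ is orientable. Indeed, the orientation cover is admissible, has the same $m$, and has no larger $\sigma_1$. Put
\[
\sigma=\sigma_1(M),\qquad \eps=\sqrt{m(M)},\qquad k=\frac n{n-1},\qquad\text{so that}\quad 4\theta_n=k+2 .
\]
\emph{From now on, multiply the metric by $\eps^{-2}$.} In the new metric, $|M|/|\Sigma|=\eps$, $\II\ge\eps g|_\Sigma$, and the first nonzero Steklov eigenvalue is $\eps\sigma$.

Write $\av f$ for the average of $f$ over $M$ and $[f]$ for its average over $\Sigma$. Let $\|f\|=\av{|f|^2}^{1/2}$, and let $\mu$ be the normalized volume. The letter $C$ denotes absolute constants, independent of $M$ and $n$. For Lipschitz vector fields $Z$ and functions $f$,
\begin{equation}\label{basic}
\av{\dv Z}=\eps^{-1}[Z\cdot\nu],\qquad \sigma\big[(f-[f])^2\big]\le\|\nabla f\|^2 .
\end{equation}

For a symmetric $2$-tensor $S$ put $\mathsf q(S)=(\tr S)^2-|S|^2$. If $X=\nabla\phi$ and $\phi_\nu=\eps\alpha$, Reilly's formula gives
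\begin{equation}\label{reilly}
[|X|^2]\le[|X^T|^2]+(n-1)\eps^2[\alpha^2]\le\av{\mathsf q(\nabla^2\phi)}+2[X^T\cdot\nabla\alpha].
\end{equation}
Taking $\Delta\phi=1$ and $\alpha=1$ yields the well-known bound \cite{Ros}
\begin{equation}\label{ros}
m(M)=\eps^2\le1/n .
\end{equation}
Let $u$ be a first Steklov eigenfunction with $[u]=0$ and $[u^2]=1$. Then $\|\nabla u\|^2=\sigma$. Taking $\phi=u$ and $\alpha=\sigma u$ in \eqref{reilly} yields Escobar's inequality
\begin{equation}\label{escobar}
\|\nabla^2u\|^2+(n-1)\eps^2\sigma^2\le(2\sigma-1)\big[|(\nabla u)^T|^2\big].
\end{equation}
In particular $\sigma>1/2$.

\subsection{The thickness function}
Let $j\in\{1,2\}$ and $\gamma\in(0,1]$. For $s>0$ put $p(s)=s^{-j}/j+\gamma s$.

\begin{lemma}\label{cap}
For every sufficiently small $\delta\in(0,1]$ there is a smooth function $s$ on $M$, with $0<s\le\gamma^{-1/(j+1)}$, such that
\[
W=\sqrt{\delta^2+|\nabla s|^2},\qquad Y=-2\eps\,\nabla s/W
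\]
satisfy $\dv Y=-p'(s)=s^{-j-1}-\gamma$ in $M$ and $Y\cdot\nu=\eps$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $s_1=\gamma^{-1/(j+1)}$, the zero of $p'$. Choose a smooth $\chi\ge0$ that equals $\operatorname{dist}(\cdot,\Sigma)/\sqrt3$ near $\Sigma$. It satisfies the capillary boundary condition with $\beta=-1/2$. Since $p'(s)\to-\infty$ as $s\downarrow0$, there is $s_0\in(0,s_1/2)$ with $p'(2s_0)\le2\eps\min\mathcal M\chi$. Extend $p'/(2\eps)$ from $[s_0,s_1]$ to a smooth function $\Psi$ on $\mathbb R$ whose derivative lies between two positive constants.

Suppose that $\delta\max\chi\le s_0$, and solve $\mathcal Mz=\Psi(\delta z)$ with $\beta=-1/2$. Since $z_\nu<0$, the maximum of $z$ is attained in the interior. There $\mathcal Mz\le0$, so $\delta z\le s_1$ on $M$.

The function $\underline z=s_0/\delta+\chi$ satisfies $\mathcal M\underline z\ge\Psi(\delta\underline z)$ and the same boundary condition. Subtract the equation for $z$, multiply by $(\underline z-z)_+$ and integrate by parts. Since the map $V\mapsto V/\sqrt{1+|V|^2}$ is monotone,
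\[
\int_M\big(\Psi(\delta\underline z)-\Psi(\delta z)\big)(\underline z-z)_+\le0 .
\]
Hence $z\ge\underline z$. So $s=\delta z$ takes values in $[s_0,s_1]$ and has the required properties.
\end{proof}

For such an $s$ we have $|Y|\le2\eps$, and every Lipschitz $f$ satisfies
\begin{equation}\label{transfer}
[f]=\av{(s^{-j-1}-\gamma)f+Y\cdot\nabla f}.
\end{equation}
Define
\[
a=p(s)+\frac{2\eps\delta^2}{W},\qquad B=-Y\cdot\nabla s=\frac{2\eps|\nabla s|^2}{W}.
\]
Then $p(s)\le a\le p(s)+2\eps\delta$ and $B\ge0$. We have no pointwise upper bound for $B$. It is therefore essential that no term $B^2$ appears in the next inequality.

\begin{lemma}\label{key}
Let $f$ be smooth, and put $c=\av{(ka+B)f}+[sf]$. Let $X=\nabla\phi$, where
\begin{equation}\label{phi}
\Delta\phi=c-(ka+B)f\ \text{ in }M,\qquad \phi_\nu=\eps sf\ \text{ on }\Sigma .
\end{equation}
There is a symmetric tensor $Q$ with $\tr Q=c$ such that
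\begin{equation}\label{kato}
\big|\nabla|X|\big|\le|Q|+(a+B)|f|\quad\text{almost everywhere},
\end{equation}
and
\begin{multline}\label{master}
[|X|^2]+\|Q\|^2+\av{(ka^2+2aB)f^2}+2[asf^2]\\
\le c^2+2\av{(a+B)|X||\nabla f|}+2\big[s|X||\nabla f|\big].
\end{multline}
\end{lemma}

\begin{proof}
The choice of $c$ makes \eqref{phi} solvable. The tensor $\Pi=2\eps W^{-1}ds\otimes ds$ is nonnegative, has rank at most one, and has trace $B$. Put
\[
T=(a+B)g-\Pi,\qquad P=\frac a{n-1}\,g+\Pi,\qquad Q=\nabla^2\phi+fP .
\]
Then $ag\le T\le(a+B)g$ and $0\le P\le(a+B)g$. The latter gives \eqref{kato}. Moreover,
\[
\tr P=ka+B,\qquad(\tr P)g-P=T,\qquad \mathsf q(P)=ka^2+2aB .
\]
Hence $\tr Q=c$. Expanding $\mathsf q(Q)$, with a colon denoting the inner product of tensors, gives
\begin{equation}\label{square}
\mathsf q(\nabla^2\phi)+2f\,T:\nabla^2\phi=c^2-|Q|^2-(ka^2+2aB)f^2 .
\end{equation}

The tensor $T=(p(s)+2\eps W)g+Y^\flat\otimes ds$ is the stress-energy tensor of the capillary problem. It is divergence free: since $2\eps\,dW=-\nabla^2s(Y,\cdot)$,
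\[
\dv T=p'(s)\,ds+2\eps\,dW+(\dv Y)\,ds+\nabla^2s(Y,\cdot)=0 .
\]
On $\Sigma$ we have $T(\nu,X)=\eps X^T\cdot\nabla s+\eps sf\,T(\nu,\nu)$. The divergence theorem for $fT(X,\cdot)$ therefore gives
\begin{equation}\label{stress}
[fX^T\cdot\nabla s]=\av{f\,T:\nabla^2\phi+T(\nabla f,X)}-[sf^2T(\nu,\nu)] .
\end{equation}
By \eqref{reilly} with $\alpha=sf$,
\[
[|X|^2]\le\av{\mathsf q(\nabla^2\phi)}+2[fX^T\cdot\nabla s]+2[sX^T\cdot\nabla f].
\]
Insert \eqref{stress} and then \eqref{square}. The bounds $ag\le T\le(a+B)g$ give \eqref{master}.
\end{proof}

\subsection{Dimension-free estimates}
We first use Lemma \ref{key} with $f=1$. It shows that the boundary measure is close to an interior measure whose density is well spread out.

\begin{lemma}\label{dens}
There is a smooth $b\ge0$ on $M$ with $\av{b^{4/3}}\le2$ and $\mu\{b\ge10^{-4}\}\ge0.51$, such that every Lipschitz $f$ satisfies
\begin{equation}\label{close}
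\big|[f]-\av{bf}\big|\le2\eps\av{|\nabla f|}.
\end{equation}
\end{lemma}

\begin{proof}
Take $j=2$. Put $\xi=s^{-2}$ and $b=\dv Y=\xi^{3/2}-\gamma\ge0$. Then \eqref{transfer} gives \eqref{close} and $\av{\xi^{3/2}}=1+\gamma$. By H\"older's inequality, $\av{\xi^2}\ge1$, while $\av\xi$ and $\av{\xi^{1/2}}$ are at most $1+\gamma$.

We have $\xi/2\le a\le\xi/2+\gamma^{2/3}+2\delta$. By \eqref{transfer},
\[
[s]=\av{\xi-\gamma s-B},\qquad
2[as]\ge[1/s]=\av{\xi^2-\gamma\xi^{1/2}+B\xi}\ge\av{\xi^2}-2\gamma .
\]
Apply Lemma \ref{key} with $f=1$. Then
\[
0<c=\av{ka+\xi-\gamma s}\le(1+k/2)\av\xi+C(\gamma^{2/3}+\delta).
\]
Since $|Q|^2\ge c^2/n$ and $1-1/n=1/k$, inequality \eqref{master} gives
\[
\Big(1+\frac k4\Big)\av{\xi^2}\le\frac1k\Big(1+\frac k2\Big)^2\av\xi^2+C(\gamma^{2/3}+\delta).
\]
As $k\ge1$, we have $\frac{(k+2)^2}{k(k+4)}\le\frac95$. Taking $\gamma\le10^{-4}$ and $\delta$ both small enough, we obtain
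\[
1\le\av{\xi^2}\le1.9\av\xi^2\le2 .
\]
Thus $\av{b^{4/3}}\le2$ and $\av\xi\ge0.7$. By the Paley--Zygmund inequality, $\xi\ge0.01\av\xi$ on a set of measure at least $0.99^2/1.9>0.51$. On that set, $b\ge0.007^{3/2}-10^{-4}>10^{-4}$.
\end{proof}

\begin{lemma}\label{poinc}
Every Lipschitz $f$ satisfies $\|f-[f]\|\le C\|\nabla f\|$.
\end{lemma}

\begin{proof}
Let $U=\{b\ge10^{-4}\}$. By \eqref{close}, \eqref{basic}, $\sigma>1/2$ and $\eps\le1$,
\begin{equation}\label{onU}
10^{-4}\int_U\big|f-[f]\big|\,d\mu\le\big[\,|f-[f]|\,\big]+2\eps\|\nabla f\|\le4\|\nabla f\| .
\end{equation}
Let $\mu(A)\ge1/2$, and apply this to $d=\operatorname{dist}(\cdot,A)$. By Markov's inequality, the set $\{|d-[d]|\le r_0\}$ has measure at least $0.505$, where $r_0=10^7$. This set meets $A$, so $[d]\le r_0$. Hence $\mu\{d<3r_0\}\ge0.505$.

Milman's theorem now gives $\|f-\av f\|\le C\|\nabla f\|$ for all Lipschitz $f$. Together with \eqref{onU} and $\mu(U)\ge1/2$, this gives $|\av f-[f]|\le C\|\nabla f\|$. The lemma follows.
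\end{proof}

\begin{lemma}\label{reg}
If $\sigma\le7/8$ and $\eps\sqrt{2\sigma-1}\le1/20$, then $[|\nabla u|^2]\le C$ and $\|\nabla^2u\|\le C$.
\end{lemma}

\begin{proof}
Put $v=|\nabla u|$ and $D=[v^2]^{1/2}$. We have $\|v\|\le1$. By \eqref{escobar}, $\|\nabla v\|^2\le(2\sigma-1)D^2$, and so $2\eps\|\nabla v\|\le D/10$. By \eqref{basic},
\[
D^2-[v]^2\le\frac{2\sigma-1}{\sigma}D^2\le\frac67D^2 .
\]
Hence $[v]\ge D/3$. By \eqref{close},
\[
\av{bv^2}\le D^2+4\eps\|v\|\,\|\nabla v\|\le(D+1)^2 .
\]
For $\Lambda=200^3$ we have $\av{b\,\mathbf 1_{\{b>\Lambda\}}}\le2\Lambda^{-1/3}=1/100$. Use \eqref{close} again, and the Cauchy--Schwarz inequality on $\{b>\Lambda\}$:
\[
\frac D3\le[v]\le\av{bv}+\frac D{10}\le\Lambda+\frac{D+1}{10}+\frac D{10}.
\]
Thus $D\le C$. The Hessian bound follows from \eqref{escobar}.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Put $\gamma=m(M)^{1/3}=\eps^{2/3}$. We must show that $k+2\le4\sigma+C\gamma$. We may assume that $\sigma\le\theta_n\le7/8$. We may also assume that $\gamma$ is below a small absolute constant, since otherwise it suffices to enlarge $C$. In particular, Lemma \ref{reg} applies.

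Take $s$ from Lemma \ref{cap} with $j=1$ and this $\gamma$. Then $\gamma s^2\le1$ and $\eps=\gamma^{3/2}$. Hence, for $\gamma\le1/2$,
\begin{equation}\label{pointwise}
\eps\le\gamma,\qquad \eps s\le\gamma,\qquad \frac1s\le a\le\frac3s,\qquad a-\gamma s\le\frac1s+2\gamma .
\end{equation}

The number $c$ in Lemma \ref{key} is linear in $f$ and is positive for $f=1$. So there is $t\in\mathbb R$ such that $c=0$ for
\[
f=\frac{u-t}{\sqrt{1+t^2}}.
\]
Put $v=|\nabla f|$. Using Lemmas \ref{poinc} and \ref{reg}, we have
\begin{equation}\label{fbounds}
[f^2]=1,\qquad\|v\|^2\le\sigma,\qquad\|f\|\le C,\qquad\|\nabla v\|\le C .
\end{equation}
By \eqref{transfer}, $1=\av{(s^{-2}-\gamma)f^2+2fY\cdot\nabla f}$. Therefore
\begin{equation}\label{fs}
\big|\,\|f/s\|^2-1\big|\le C\gamma .
\end{equation}
Let $\phi$, $X$, $Q$ be as in Lemma \ref{key}, with $[\phi]=0$. Put $x=|X|$.

\medskip\noindent\emph{Step 1: $\|x\|\le C$.}
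Multiply \eqref{phi} by $\phi$, integrate by parts, and apply \eqref{transfer} to $sf\phi$. The terms containing $B$ cancel:
\begin{align*}
\|x\|^2&=\av{(ka+B)f\phi}+[sf\phi]
=\av{(ka+s^{-1}-\gamma s)f\phi+sY\cdot\nabla(f\phi)}\\
&\le C\|f/s\|\,\|\phi\|+2\gamma\big(\|v\|\,\|\phi\|+\|f\|\,\|x\|\big).
\end{align*}
By Lemma \ref{poinc}, $\|\phi\|\le C\|x\|$. With \eqref{fbounds} and \eqref{fs}, this gives $\|x\|\le C$.

\medskip\noindent\emph{Step 2: the main terms.}
Put
\[
I=\av{Bf^2/s}^{1/2},\qquad y=\eps x+\gamma v,\qquad E=\av{y\,|\nabla x|}.
\]
Note that $\|y\|\le C\gamma$. Since $c=0$ and $as\ge1$, inequality \eqref{master} gives
\[
\|Q\|^2+2I^2+k\|f/s\|^2+2\le2\av{(a+B)xv}-[x^2-2sxv].
\]
By \eqref{transfer},
\[
[x^2-2sxv]=\av{(s^{-2}-\gamma)(x^2-2sxv)+2Bxv+2(x-sv)\,Y\cdot\nabla x-2sx\,Y\cdot\nabla v}.
\]
The terms $2Bxv$ cancel. By \eqref{pointwise}, the right side of the preceding inequality is therefore at most
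\[
\av{\frac{4xv}{s}-\frac{x^2}{s^2}}+\gamma\av{x^2+4xv+4x|\nabla v|}+4E .
\]
The first term is at most $4\|v\|^2\le4\sigma$. The second is at most $C\gamma$. Using \eqref{fs}, we conclude that
\begin{equation}\label{almost}
\|Q\|^2+2I^2+k+2\le4\sigma+C\gamma+4E .
\end{equation}

\medskip\noindent\emph{Step 3: absorbing $E$.}
Put $J=\av{sBy^2}^{1/2}$. By \eqref{kato} and the Cauchy--Schwarz inequality,
\begin{equation}\label{E}
E\le\|y\|\big(\|Q\|+3\|f/s\|\big)+IJ\le C\gamma(1+\|Q\|)+IJ .
\end{equation}
To bound $J$, apply \eqref{transfer} to the nonnegative function $s^2y^2$:
\[
0\le[s^2y^2]\le\av{y^2-2sBy^2+2s^2y\,Y\cdot\nabla y}.
\]
Here
\[
s^2|Y\cdot\nabla y|\le2\eps s^2\big(\eps|\nabla x|+\gamma|\nabla v|\big)\le2\gamma^2|\nabla x|+2\gamma|\nabla v| .
\]
Hence
\[
2J^2\le\|y\|^2+4\gamma^2E+4\gamma\|y\|\,\|\nabla v\|\le C\gamma^2(1+E).
\]
Substituting this in \eqref{E} gives $E\le C\gamma(1+\|Q\|^2+I^2+E)$. Since $E$ is finite and $\gamma$ is small,
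\[
E\le C\gamma\big(1+\|Q\|^2+I^2\big).
\]
Insert this in \eqref{almost}. For small $\gamma$, the terms with $\|Q\|^2$ and $I^2$ are absorbed by the left side. We obtain $k+2\le4\sigma+C\gamma$, as required. \qed

\section{Proof of Corollary \ref{C}}

Part (a) follows from Theorems \ref{A} and \ref{B} and the bound $m\le1/n$ in \eqref{ros}. Part (b) is immediate from the two theorems.

For (c), let $M$ be admissible and, without loss of generality, orientable. Suppose that $\sigma=\sigma_1(M)$ satisfies $2\sigma-1\le1/400$. Then Lemma \ref{reg} applies, and \eqref{escobar} gives
\[
\tfrac12\,m(M)\le(n-1)\eps^2\sigma^2\le C(2\sigma-1).
\]
Theorem \ref{B} now yields $\sigma\ge\frac34-C(2\sigma-1)^{1/3}$ with an absolute constant $C$. This bounds $2\sigma-1$ below by a positive absolute constant. \qed

\end{document}
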